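\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\def\reals{{\mathbb R}}
\def\cplx{{\mathbb C}}
\def\Q{{\mathbb Q}}
\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\E{{\mathbb E}}
\def\eps{{\varepsilon}}
\def\cL{{\mathcal L}}
\def\cI{{\mathcal I}}
\def\ord{{\mathrm{ord}}}

\begin{document}

\title{Distinct distances between rational points in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that any $n$ points in the plane with rational coordinates determine
$$
\Omega\left(n/(\log n)^{1-c}\right)
$$
distinct distances, for an absolute constant $c>0$. Nothing is assumed about the
size of the coordinates. The same holds, with constants depending on the field,
when the coordinates lie in any fixed real number field.

For these sets, which include all subsets of the square and triangular lattices,
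this improves the bound $\Omega(n/\log n)$ of Guth and Katz by a power of the
logarithm, in the direction of Erd{\H o}s's conjectured $\Omega(n/\sqrt{\log n})$.
We apply the Guth--Katz bound on point-line incidences in three dimensions inside
$p$-adic cells, and deduce that a set that comes close to their distance bound is
evenly distributed modulo many primes at once. A sieve then shows that such a set
cannot exist.
\end{abstract}

\section{Introduction}

Let $P$ be a set of $n\ge2$ distinct points in the plane, and let $D(P)$ denote the
number of distinct distances between them. Erd{\H o}s~\cite{Er46} observed in 1946
that a square section of the integer lattice has $D(P)=O(n/\sqrt{\log n})$, and
conjectured that no set has asymptotically fewer distances.

The best known lower bound is due to Guth and Katz~\cite{GK}. Following Elekes and
Sharir~\cite{ES}, they derive it from a bound on incidences between points and
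lines in $\reals^3$. Call an orientation-preserving isometry of the plane a
\emph{motion}. For any isometry $g$, put $P_g=\{x\in P \mid g(x)\in P\}$.
A \emph{distance quadruple} is a tuple $(x,y,x',y')\in P^4$ with
$|x-y|=|x'-y'|\ne0$.

\begin{theorem}[Guth and Katz~\cite{GK}] \label{th:gk}
(a) The number of incidences between $M$ points and $N$ lines in $\reals^3$, with
at most $s$ of the lines in any plane, is
$$
O\left(M^{1/2}N^{3/4}+M^{2/3}N^{1/3}s^{1/3}+M+N\right).
$$
(b) For each $r\ge2$, there are $O(n^3/r^2)$ motions $g$ with $|P_g|\ge r$. Hence
$P$ has $O(n^3\log n)$ distance quadruples, and $D(P)=\Omega(n/\log n)$.
\end{theorem}

See Sharir and Solomon~\cite{SS} for this form of part (a). The square lattice
has $\Theta(n^3\log n)$ distance quadruples~\cite{GK}, so a better count of
quadruples cannot improve the bound on $D(P)$, even when $P\subset\Z^2$. To our
knowledge, no better bound was known for general subsets of $\Z^2$. Our main
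result is the following.

\begin{theorem} \label{th:main}
For every number field $F\subset\reals$ there is a constant $c_F>0$ such that every
set $P\subset F^2$ of $n$ points satisfies
$$
D(P)=\Omega\left(\frac{n}{(\log n)^{1-c_F}}\right),
$$
where the constant of proportionality depends only on $F$.
\end{theorem}

All that we use about $F$ is that it has many embeddings into $p$-adic fields.
Identify the plane with $\cplx$, and put
$$
X_0=\exp\left((\log\log n)^4\right),\qquad X_1=\exp\left((\log n)^{1/7}\right).
$$

\begin{theorem} \label{th:gen}
There is an absolute constant $c>0$ with the following property. Let
$\mathbf k\subset\cplx$ be a field that is closed under complex conjugation, let
$P\subset\mathbf k$ be a set of $n$ points, and let $\Pi$ be a set of primes
$p\in[X_0,X_1]$ for which $\mathbf k$ embeds into $\Q_p$. Then, with an absolute
constant of proportionality,
$$
D(P)=\Omega\Bigl(\frac{n}{\log n}\exp\Bigl(c\sum_{p\in\Pi}\frac1p\Bigr)\Bigr).
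$$
\end{theorem}

To deduce Theorem~\ref{th:main}, take $\mathbf k=F(i)$, let $d$ be the degree of its
Galois closure, and let $\Pi$ consist of the primes in $[X_0,X_1]$ that split
completely in that closure. By the prime ideal theorem,
$\sum_{p\in\Pi}1/p=(\frac1{7d}+o(1))\log\log n$, so we may take $c_F=c/(8d)$.
For $F=\Q$ these are the primes $p\equiv1\pmod 4$ in the range.

\medskip

\noindent{\bf Remarks.}
(1) The bound does not depend on the diameter of $P$ or on the heights of its
coordinates. In particular, every set $A$ of at least two integers satisfies
$$
\left|\{(a-b)^2+(a'-b')^2\mid a,b,a',b'\in A\}\right|
=\Omega\left(|A|^2/(\log|A|)^{1-c_\Q}\right).
$$

\noindent
(2) Theorem~\ref{th:main} extends to coordinates in a purely transcendental
extension of $F$. Indeed, one can substitute rational numbers for the
transcendentals so that the points stay distinct, and equal distances stay equal.

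\smallskip

\noindent
(3) We do not improve the Guth--Katz bound for arbitrary real coordinates, and our
exponent is far from the conjectured one. We return to both points in the
concluding section.

\medskip

The proof has two parts.

\noindent{\bf (i)}
If $D(P)$ is close to $n/\log n$, then Theorem~\ref{th:gk}(b) is nearly tight for
some $r$. We show that this forces a large part of $P$ to be evenly distributed
modulo all products of not too many primes of $\Pi$. Here we apply
Theorem~\ref{th:gk}(a) to subsets of the lines that are defined by $p$-adic
conditions, and combine it with entropy and sum-product estimates.

\noindent{\bf (ii)}
Let $\lambda$ be the typical number of prime factors, above the primes of $\Pi$, of
a difference $x-y$. If $|x-y|=|x'-y'|$, then these factors are shared out between
$x'-y'$ and its complex conjugate, so one of the two receives at most about
$\lambda/2$ of them. A sieve shows that this happens for only
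$n^3(\log n)^{1-\Omega(1)}$ quadruples when $\lambda=\Omega(\log\log n)$. Thus the
typical pairs of points form few quadruples, and must span many distances.

\paragraph{Background.}
The distances in sections of a lattice can be counted by classical number theory;
see Moree and Osburn~\cite{MO}, and see Cilleruelo, Sharir and Sheffer~\cite{CSS}
for a comparison with the count of quadruples. In higher dimensions the problem has
recently been solved, up to a factor $n^{o(1)}$ in $\reals^3$ by Tidor, Yu and
Zakharov~\cite{TYZ}, and up to a constant factor in every dimension $d\ge3$
in~\cite{OA1}. In the plane, it is shown in~\cite{OA2} that almost every point of
$P$ has $n^{1-o(1)}$ distinct distances to the others. That proof factors the
squared distance over a number field and uses nested partitions at its places, as
we do. It then relies on the product formula, which plays no role here. Valuations
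with finite residue field were used for incidence bounds by Bays and
Martin~\cite{BM}.

The idea of counting prime factors in part (ii) is that of Erd{\H o}s's
multiplication table theorem~\cite{Er60}. In part (i), the passage from many rich
affine maps to additive structure goes back to Elekes~\cite{El}. The sum-product
argument follows those of Bourgain, Katz and Tao~\cite{BKT} and of
Bourgain~\cite{Bo}; see also Bourgain, Gamburd and Sarnak~\cite{BGS} for
square-free moduli.

\section{Proof of Theorem~\ref{th:gen}}

For each $p\in\Pi$ fix an embedding $\iota:\mathbf k\to\Q_p$. It gives two
\emph{places}, namely $v:z\mapsto\iota(z)$ and $\bar v:z\mapsto\iota(\bar z)$, each
of which we call the conjugate of the other. We write $p_v$ for the prime of a place
$v$, and $\ord_v$ for the valuation that it induces on $\mathbf k$. For a set $S$ of
places put $q_S=\prod_{v\in S}p_v$. Set
$$
\lambda=\sum_v\frac1{p_v},\qquad K=e^{c\lambda},\qquad m=\lceil10\lambda\rceil,
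\qquad \Lambda=(\log n)^{1/2},\qquad \eta=(\log n)^{-1/5}.
$$
Logarithms are natural. All implied constants, and the constants $c_0,c_1,c_2,c_3$
below, are absolute and independent of $c$, which is chosen sufficiently small in
terms of them.

When $\lambda$ is bounded, the theorem follows from Theorem~\ref{th:gk}(b). We may
thus assume that $\lambda$, and hence also $K$ and $n$, is sufficiently large. By
Mertens's theorem, $\lambda\le\frac27\log\log n$. Therefore $K\le(\log n)^c$,
$m\le3\log\log n$, and $q_S\le e^{\Lambda/10}$ whenever $|S|\le m$. We assume that
\begin{equation} \label{eq:few}
D(P)\le Kn/\log n,
\end{equation}
and derive a contradiction. By the Cauchy--Schwarz inequality, any set $G$ of
ordered pairs of distinct points of $P$ gives at least $|G|^2/D(P)$ distance
quadruples with both pairs in $G$.

\paragraph{Localizing the incidence bound.}
A motion has the form $g(z)=uz+b$ with $u\bar u=1$, and we call $u$ its
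\emph{multiplier}. If $|P_g|\ge2$ then $u,b\in\mathbf k$, so each place turns $g$
into an affine map of $\Q_p$. Each distance quadruple determines a unique motion
with $g(x)=x'$ and $g(y)=y'$.

The \emph{scale} of $g$ is the power of two $R$ with $R\le|P_g|<2R$. It is a
\emph{middle scale} if $e^{2\Lambda}\le R\le ne^{-2\Lambda}$. By
Theorem~\ref{th:gk}(b), each scale $R\ge2$ contributes $O(n^3)$ to
$\sum_g|P_g|^2$, so those that are not middle scales contribute $O(\Lambda n^3)$
in total.

Fix a middle scale $R$. A \emph{flag} is a triple $(g,x,x')$, where $g$ is a motion
of scale $R$, $x\in P_g$, and $x'=g(x)$. We give each flag the \emph{weight}
$R/n^3$. As there are $O(n^3/R^2)$ motions of scale $R$,
\begin{equation} \label{eq:triv}
\text{a set with at most $\eps R$ flags of each motion has weight $O(\eps)$.}
\end{equation}

The motions other than translations can be identified with the points of
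$\reals^3$ so that those taking $x$ to $x'$ form a line. Distinct pairs $(x,x')$ give
distinct lines, and the lines with a common $x$ are pairwise
skew~\cite[Section 2]{GK}. After rotating the second copy of $P$ by a generic angle,
none of the finitely many motions of scale $R$ is a translation. We therefore
refer to the pairs $(x,x')\in P^2$ as \emph{lines}. No plane contains more than $n$
of them, and the flags are their incidences with the motions of scale $R$.

\begin{lemma} \label{le:loc}
Let $\theta,\eps\ge e^{-\Lambda}$.

\noindent
(a) Let $\cL$ be a set of at most $\theta n^2$ lines. The flags with line in $\cL$
have weight $O(\theta^{3/4})$. Those among them whose motion is incident to at least
$\eps R$ lines of $\cL$ have weight $O(\theta^{3/2}/\eps)$.

\noindent
(b) Let $\theta\le1$, and consider disjoint sets of lines, called cells, each of size
at most $\theta n^2$. The flags that lie in a cell with at least $\eps R$ lines
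incident to their motion have weight $O(\theta^{1/2}/\eps)$. A set of flags in which
the flags of each motion lie in a single cell has weight $O(\theta^{1/4})$.
\end{lemma}

\begin{proof}
We begin with the second claim of (a). Put $r=\eps R\ge e^\Lambda$; we may assume
that $r<2R$. If there are $I$ flags of the kind considered, they involve at most
$I/r$ motions. Substituting this into Theorem~\ref{th:gk}(a) and solving for $I$,
we get
$$
I=O\left(\theta^{3/2}n^3/r+\theta n^3/r^2+\theta n^2\right).
$$
The first term dominates, because $\theta^{-1/2}\le r\le\theta^{1/2}n$. This proves
the second claim, and the first follows from it and (\ref{eq:triv}), with
$\eps=\theta^{3/4}$. For (b), merge the cells into $O(1/\theta)$ sets of size at
most $2\theta n^2$, and apply (a) to each. The last claim follows with the help of
(\ref{eq:triv}), taking $\eps=\theta^{1/4}$.
\end{proof}

We write $H(\cdot)$ for Shannon entropy and $I(\cdot\,;\cdot)$ for mutual information.

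\begin{lemma} \label{le:ent}
Let $\cI$ be a set of flags of weight at least $1/L$, where $2\le L\le e^{\Lambda/2}$.

\noindent
(a) There is $x_0\in P$ such that the flags $(g,x,x')\in\cI$ for which the line
$(x_0,x')$ also occurs in $\cI$ have weight $\Omega(L^{-3})$.

\noindent
(b) A uniformly random flag of $\cI$ satisfies $H(x,x')\ge2\log n-O(\log L)$.

\noindent
(c) If $\psi$ is a function of the line $(x,x')$ that takes at most $e^\Lambda$ values
on $\cI$, then $H(\psi)\le2H(\psi\mid g)+O(\log L)$.
\end{lemma}

\begin{proof}
(a) Take $\theta$ to be a small constant multiple of $L^{-4/3}$. By
Lemma~\ref{le:loc}(a), the flags of $\cI$ whose point $x'$ is the second point of at
most $\theta n$ lines of $\cI$ have weight at most $1/(2L)$. Each of the other flags
satisfies the condition with probability at least $\theta$, for a random $x_0\in P$.

(b) Let $\xi\le n^2$ be $n^2$ times the probability of the line $(x,x')$. At most
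$n^2/T$ lines have $\xi\ge T$, so Lemma~\ref{le:loc}(a) gives
$\Pr[\xi\ge T]=O(L\min\{T,e^\Lambda\}^{-3/4})$. Hence
$2\log n-H(x,x')=\E\log\xi\le O(\log L)$.

(c) Let $\cL_y$ be the set of lines of $\cI$ with $\psi=y$, and put
$\theta_y=|\cL_y|/n^2+e^{-\Lambda}$, so that $\sum_y\theta_y\le2$. For $T\ge1$,
Lemma~\ref{le:loc}(a), summed over $y$, shows that $g$ is incident to at least
$TR\,\theta_\psi^{1/2}$ lines of $\cL_\psi$ with probability $O(L/T)$. Also
$\E\log\theta_\psi\le\log2-H(\psi)$, by Jensen's inequality. Thus
$$
H(x\mid g,\psi)\le\log R-\tfrac12H(\psi)+O(\log L).
$$
On the other hand, $H(x\mid g)=\log|\cI|-H(g)\ge\log R-O(\log L)$. The difference
$H(x\mid g)-H(x\mid g,\psi)$ equals $H(\psi\mid g)$, and the claim follows.
\end{proof}

\paragraph{The multipliers are spread out modulo $p$.}
We need the following consequence of the fact that $\F_p$ has no proper nonzero
subgroup.

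\begin{lemma} \label{le:fp}
Let $p$ be a sufficiently large prime, let $Y,Y'$ be random elements of $\F_p$, and
put $Z=Y'-Y$ and $\delta=I(Y;Z)+I(Y';Z)+I(Y;Y')$. If $H(Y,Y')\le\frac1{10}\log p$,
then $H(Y,Y')=O(\delta\log p)$.
\end{lemma}

\begin{proof}
The entropic Ruzsa distance between two distributions on an abelian group is
$H(U-V)-\frac12H(U)-\frac12H(V)$, where $U,V$ are independent and have these
distributions. Let $d_z$ be the distance between the distributions of $Y'$ and of
$-Y$, both conditioned on $Z=z$. The entropic Balog--Szemer\'edi--Gowers
lemma~\cite[Lemma A.2]{GGMT} states that
$$
\E\, d_Z\le3I(Y;Y')+2H(Z)-H(Y)-H(Y'),
$$
and the right-hand side equals $\delta$. By Green, Manners and
Tao~\cite[Theorem 1.3]{GMT}, there is an absolute $\eps_0>0$ such that two
distributions at distance $d\le\eps_0$ are both within distance $O(d)$ of the uniform
distribution on some finite subgroup. So for each $z$, the entropy
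$h_z=H(Y'\mid Z=z)$ falls under one of the three cases
$$
d_z>\eps_0,\qquad h_z=O(d_z),\qquad h_z\ge\log p-O(1).
$$
The first case has probability $O(\delta)$. So does the third. Indeed, let $T$ be the
set of values that $Y'$ takes with probability at least $p^{-1/2}$. Then
$|T|\le p^{1/2}$ and $\Pr[Y'\in T]\ge4/5$, whereas $\Pr[Y'\in T\mid Z=z]\le1/5$ in
the third case. By Pinsker's inequality, this case has probability $O(I(Y';Z))$.
It follows that $H(Y'\mid Z)=O(\delta\log p)$. Finally,
$H(Y,Y')\le H(Y)+H(Y')\le2H(Y'\mid Z)+\delta$.
\end{proof}

In the next two lemmas we fix one place, and use it to regard $\mathbf k$ as a
subfield of $\Q_p$. A \emph{ball of level $r$} is a coset of $p^r\Z_p$. It is the union
of $p$ balls of level $r+1$, its \emph{children}. After choosing a center $o$ of the
ball, we label the child that contains $x$ by $(x-o)/p^r\bmod p\in\F_p$. For nonzero
$z,z'\in\Q_p$, write $z\sim z'$ if $z/z'\in1+p\Z_p$.

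\begin{lemma} \label{le:mult}
There is $c_0>0$ such that, for every middle scale and every function
$a:P^2\to\Q_p\setminus\{0\}$, the flags whose multiplier satisfies $u\sim a(x,x')$ have
weight at most $p^{-c_0}$.
\end{lemma}

\begin{proof}
It suffices to prove a bound $p^{-c_1}$ for constant functions $a$. Indeed, for a
general $a$, partition the lines into cells according to the $\sim$-class of
$a(x,x')$, and put $\theta=p^{-c_1/2}$. The relevant flags of each motion lie in a
single cell. By Lemma~\ref{le:loc}(b), the cells of size at most $\theta n^2$
contribute weight $O(\theta^{1/4})$. Each of the at most $1/\theta$ other cells
contributes at most $p^{-c_1}$.

Let then $a$ be constant, and suppose that the flags with $u\sim a$ have weight
greater than $p^{-c_1}$. We divide the second copy of $P$ by $a$; from now on, all balls
around second points $x'$ refer to this rescaled copy. Each of our motions then has
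multiplier in $1+p\Z_p$, so it maps balls to balls of the same level.

\smallskip
\noindent\emph{Choosing a level.}
Put $N=\exp(\log^3p)$, and note that $p^2N^{36}\le e^\Lambda$. For $j\le27$, let
$\rho_j(x)$ be the largest level at which the ball around $x$ contains at least $n/N^j$
points of $P$, and define $\rho'_j(x')$ in the same way in the second copy. We claim
that, for $1\le j\le9$, our flags with $\rho'_j(x')>\rho_{3j}(x)$ have weight
$O(N^{-1/4})$.

Fix $g$, and consider its flags for which the ball of level $\rho'_j(x')$ around $x'$
contains fewer than $RN^{-j-1/4}$ points of $g(P_g)$. The maximal balls among these
are disjoint, so there are at most $N^j$ of them, and thus at most $RN^{-1/4}$ such
flags. By (\ref{eq:triv}) we may ignore them. For each of the other flags with
$\rho'_j(x')>\rho_{3j}(x)$, the ball $B$ of level $\rho_{3j}(x)+1$ around $x$ contains at
least $RN^{-j-1/4}$ points of $P_g$. These balls $B$ are maximal among the balls with
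fewer than $n/N^{3j}$ points of $P$, so any two are equal or disjoint. Applying
Lemma~\ref{le:loc}(b) to the cells $(B\cap P)\times P$ bounds the weight by
$O(N^{-3j/2+j+1/4})$, which proves the claim.

The claim also holds with the two copies interchanged. After discarding weight
$O(N^{-1/4})$, all our flags therefore satisfy
$$
\rho'_1(x')\le\rho_3(x)\le\rho'_9(x')\le\rho_{27}(x).
$$
Apply Lemma~\ref{le:ent}(a), and put $r_0=\rho_3(x_0)$. We get a set $\cI$ of flags, of
weight at least $1/L$ with $L=p^{4c_1}$, on which
$$
\rho'_1(x')\le r_0\le\rho'_9(x')\le\rho_{27}(x).
$$
The \emph{state} of a flag at level $r$ is the pair of balls of level $r$ around $x$ and
$x'$. At level $r_0+1$, the flags of $\cI$ have at most $pN^{27}\cdot pN^9\le e^\Lambda$
states, and each of these states contains at most $n^2/N$ lines.

\smallskip
\noindent\emph{Revealing the levels one at a time.}
Take a uniformly random flag of $\cI$. Start at a level so low that there is only one
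state. Given a state $\sigma$ of level at most $r_0$, let $Y,Y'\in\F_p$ be the labels of
the children that contain $x,x'$, and put $Z=Y'-Y$. A subscript $\sigma$ denotes
conditioning on $\sigma$. Since the multiplier lies in $1+p\Z_p$, the value of $Z$ is
determined by $g$ and $\sigma$. Put
$$
\delta_\sigma=I_\sigma(Y;g)+I_\sigma(Y';g)+I_\sigma(Y;Y').
$$
The relative entropy of $(x,x')$ with respect to the uniform distribution on $P^2$ is
$O(\log L)$, by Lemma~\ref{le:ent}(b). Under the uniform distribution, $Y$ and $Y'$ are
independent given $\sigma$. The chain rule for relative entropy thus gives
\begin{equation} \label{eq:kl}
\sum_\sigma\Pr[\sigma]\,I_\sigma(Y;Y')=O(\log L),
\end{equation}
where the sum is over all states of level at most $r_0$.

Call such a state \emph{wide} if $H_\sigma(Y,Y')>\frac1{10}\log p$. Reveal the
successive states of the flag, stopping at the first wide state, or at level $r_0+1$ if
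there is none. Let $\psi_0$ be the state at which we stop. Let $\psi$ consist of
$\psi_0$ and, when $\psi_0$ is wide, of the value of $Z$ there. Let $\mathcal A$ be the
set of states that can be passed without stopping, and $\mathcal B$ the set of wide
states at which we can stop. We have
$H_\sigma(Y,Y'\mid g)=H_\sigma(Y\mid g)=H_\sigma(Y'\mid g)$ and $H_\sigma(Z\mid g)=0$, so
the chain rule yields
$$
H(\psi)-2H(\psi\mid g)=
\sum_{\sigma\in\mathcal A}\Pr[\sigma]\bigl(\delta_\sigma-2I_\sigma(Y;Y')\bigr)
+\sum_{\sigma\in\mathcal B}\Pr[\sigma]\,H_\sigma(Z).
$$
As $\psi$ is determined by the state at level $r_0+1$, Lemma~\ref{le:ent}(c) bounds the
left-hand side from above by $O(\log L)$. Moreover,
$$
2H_\sigma(Z)\ge H_\sigma(Y\mid Y')+H_\sigma(Y'\mid Y)=H_\sigma(Y,Y')-I_\sigma(Y;Y').
$$
Together with (\ref{eq:kl}), this gives
$$
\sum_{\sigma\in\mathcal A}\Pr[\sigma]\,\delta_\sigma
+\frac{\log p}{20}\Pr[\psi_0\text{ is wide}]=O(\log L)=O(c_1\log p).
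$$
If $c_1$ is small enough, we therefore reach level $r_0+1$ with probability at least
$1/2$. By Lemma~\ref{le:loc}(a), each state of that level has probability
$O(LN^{-3/4})\le N^{-1/2}$. Hence $H(\psi_0)\ge\frac14\log N=\frac14\log^3p$. But
Lemma~\ref{le:fp} applies to each $\sigma\in\mathcal A$, with
$\delta\le\delta_\sigma$, so
$$
H(\psi_0)=\sum_{\sigma\in\mathcal A}\Pr[\sigma]\,H_\sigma(Y,Y')
=O(\log p)\sum_{\sigma\in\mathcal A}\Pr[\sigma]\,\delta_\sigma=O(\log^2p).
$$
This is a contradiction, since $p\ge X_0$ is large.
\end{proof}

\paragraph{Reducing $P$ modulo $p$.}
The coordinates of $P$ may be arbitrarily large, so its points could a priori cluster
at many $p$-adic levels. We now rule this out.

\begin{lemma} \label{le:ball}
No ball contains between $\eta n$ and $(1-\eta)n$ points of $P$.
\end{lemma}

\begin{proof}
Suppose that $B$ does. There are at least $\eta n^2/2$ pairs in
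$(P\cap B)\times(P\setminus B)$. Counting the quadruples that they form, we get from
(\ref{eq:few}) that
$$
\sum_g|P_g\cap B|\cdot|P_g\setminus B|\ge\frac{\eta^2n^3\log n}{4K}\ge n^3(\log n)^{0.55}.
$$
The motions outside the middle scales contribute $O(\Lambda n^3)$ to this sum. Those
for which one of the two factors is smaller than $|P_g|/\log n$ contribute $O(n^3)$.
So for some middle scale $R$ there is a set $\mathcal M$ of at least $n^3/(R^2\log n)$
motions of scale $R$ for which both factors are at least $R/\log n$.

Call a ball \emph{light} if it contains fewer than $n/\log^{12}n$ points of $P$. Apply
Lemma~\ref{le:loc}(b) to the cells $P\times(B'\cap P)$, where $B'$ ranges over the
maximal light balls. It shows that the flags with $x\in B$ and $g(B)$ light have weight
$O(\log^{-3}n)$. Hence $g(B)$ is light for fewer than half of the motions of
$\mathcal M$.

Among the sets $B'\cap P$ with $B'$ not light, the minimal ones are disjoint. So there
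are at most $\log^{12}n$ points that together meet every ball that is not light. One of
them, $o'$, lies in $g(B)$ for at least $|\mathcal M|/(2\log^{12}n)$ motions
$g\in\mathcal M$. Fix $o\in B$. For each such $g$, and each $x\in P_g\setminus B$, we have
$$
x'-o'=u\,(x-g^{-1}(o'))\sim u\,(x-o).
$$
Thus $u\sim(x'-o')/(x-o)$ on a set of flags of weight at least $\frac12\log^{-14}n$.
Since $p\ge X_0$, this contradicts Lemma~\ref{le:mult}.
\end{proof}

For each place $v$, let $O_v$ be the smallest ball that contains more than $(1-\eta)n$
points of $P$, and let $e_v$ be its level. By Lemma~\ref{le:ball}, each child of $O_v$
contains fewer than $\eta n$ points of $P$. For $x\in P\cap O_v$, let
$\chi_v(x)\in\F_{p_v}$ be the label of its child. For a set $S$ of places, put
$$
G_S=\prod_{v\in S}\F_{p_v},\qquad \chi_S(x)=(\chi_v(x))_{v\in S}.
$$
The map $\chi_S$ is defined on the points of $P$ that lie in $O_v$ for all $v\in S$. We
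call its fibers \emph{$S$-classes}, and write $\mu_S(x)n$ for the size of the $S$-class
of $x$.

A flag is \emph{$v$-regular} if $x,x'\in O_v$ and $\ord_v(u)=0$, and is
\emph{$S$-regular} if this holds for each $v\in S$. The motion of an $S$-regular flag
maps each of these balls $O_v$ onto itself, and so induces an invertible affine map of
the ring $G_S$. At each middle scale,
\begin{equation} \label{eq:irr}
\text{the flags that are not $v$-regular have weight $O(\eta^{1/4})$.}
\end{equation}
Indeed, those with $x\notin O_v$ or $x'\notin O_v$ have weight $O(\eta^{3/4})$, by
Lemma~\ref{le:loc}(a). If $\ord_v(u)<0$, then the flags of $g$ with $x,x'\in O_v$ have
all their points $x$ in one child of $O_v$, and Lemma~\ref{le:loc}(b) applies. The case
$\ord_v(u)>0$ is symmetric.

\paragraph{Several primes at once.}
We next show that a typical $S$-class has size not much larger than $n/q_S$. In the
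following two lemmas, $A\lessapprox B$ stands for $A\le L^{O(1)}B$, and $A\approx B$
means that $A\lessapprox B\lessapprox A$. The \emph{additive energy}
$\mathsf E(A,B)$ is the number of solutions of $a-b=a'-b'$ with $a,a'\in A$ and
$b,b'\in B$. We use the Balog--Szemer\'edi--Gowers theorem, the Pl\"unnecke--Ruzsa
inequalities, and Ruzsa's triangle inequality and covering lemma, in their standard
forms with polynomial bounds~\cite[Chapters 2 and 6]{TV}.

\begin{lemma} \label{le:sp}
There is $c_2>0$ for which the following holds. Let $1\le|S|\le m$ and
$2\le L\le(\log n)^{c_2}$. Let $A\subset G_S$ be nonempty, and let $w$ be a random unit of
$G_S$. Suppose that

\noindent
(i) $\mathsf E(A,wA)\ge|A|^3/L$ for every value of $w$;

\noindent
(ii) for each $v\in S$, the component $w_v$ takes each value with probability at most
$p_v^{-c_0/3}$, and $w_vw_{\bar v}=1$ whenever $v,\bar v\in S$;

\noindent
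(iii) for each $v\in S$, at most $L\eta|A|$ elements of $A$ have the same $v$-component.

\noindent
Then $|A|\gtrapprox q_S$.
\end{lemma}

\begin{proof}
Put $N=|A|$. For sets $B,B'$ of size $\approx N$, write $B\simeq B'$ if
$|B-B'|\lessapprox N$. By Ruzsa's triangle inequality, this relation is transitive along
chains of bounded length. By (i) and the Balog--Szemer\'edi--Gowers theorem, there are
$A_w,A'_w\subset A$ of size $\approx N$ with $A_w\simeq wA'_w$. Applying the
Cauchy--Schwarz inequality to the sets $A_w\times A'_w$, we find a value $w_0$ such that,
with probability $\gtrapprox1$, both $A_w\cap A_{w_0}$ and $A'_w\cap A'_{w_0}$ have size
$\approx N$. For these $w$,
$$
A_{w_0}\simeq A_w\cap A_{w_0}\simeq w(A'_w\cap A'_{w_0})\simeq(w/w_0)A_{w_0}.
$$
Let $U$ consist of $1$ and these quotients $w/w_0$. By (ii), the projection of $U$ to
$\F_{p_v}$ has at least $p_v^{c_0/4}$ elements, for each $v\in S$.

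Put $T=A_{w_0}-A_{w_0}$, so $|T|\approx N$. By the Pl\"unnecke--Ruzsa inequalities and
the covering lemma, $T+T$, and each $uT$ with $u\in U$, can be covered by $L^{O(1)}$
translates of $T$. For $s\in G_S$, let $\|s\|$ be the logarithm of the least number of
translates of $T$ that cover $sT$. Then
$$
\|ss'\|\le\|s\|+\|s'\|,\qquad \|s\pm s'\|\le\|s\|+\|s'\|+O(\log L).
$$
A theorem of Glibichuk and Konyagin~\cite{GlK} states that for each $\gamma>0$ there are
integers $k,k'$ such that, whenever $X\subset\F_p$ has more than $p^\gamma$ elements,
every element of $\F_p$ is a sum of $k'$ products of $k$ elements of $X$. Hence there is
a set $\Sigma\subset G_S$ that projects onto each $\F_{p_v}$, all of whose elements
satisfy $\|s\|=O(\log L)$.

Let $T_v$ be the projection of $T$ to $\F_{p_v}$. It follows that
$|T_v+sT_v|\lessapprox|T_v|$ for every $s\in\F_{p_v}$. The average over $s$ of the number
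of solutions of $t_1+st_2=t_3+st_4$ in $T_v$ is at most $|T_v|^2+|T_v|^4/p_v$. So some $s$
has $|T_v+sT_v|\ge\frac12\min\{|T_v|^2,p_v\}$, and thus either $|T_v|\lessapprox1$ or
$|T_v|\gtrapprox p_v$. By (iii), $|T_v|\gtrapprox1/\eta$, which excludes the first
possibility if $c_2$ is small enough.

We now separate the places. Let $v\ne v'$ be in $S$. For each $a\in\F_{p_v}$ choose
$\sigma(a)\in\Sigma$ with $v$-component $a$. The elements
$$
\sigma(a+b)-\sigma(a)-\sigma(b)\quad(a,b\in\F_{p_v}),\qquad \sigma(u_v)-u\quad(u\in U)
$$
all vanish at $v$. Suppose that they all vanish at $v'$ too. Then
$a\mapsto\sigma(a)_{v'}$ is an additive homomorphism $\F_{p_v}\to\F_{p_{v'}}$ that sends
$u_v$ to $u_{v'}$ for each $u\in U$. It sends $1$ to $1$, so $p_{v'}=p_v$, $v'=\bar v$, and
the map is the identity. By (ii), $u_v^2=1$ for all $u\in U$, which is impossible. So one
of these elements, say $s_{v,v'}$, vanishes at $v$ but not at $v'$.

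The product $f_{v'}=\prod_{v\ne v'}s_{v,v'}$ is nonzero exactly at $v'$, and
$\|f_{v'}\|=O(m\log L)$. The sumset $\sum_{v\in S}f_vT$ has $\prod_v|T_v|$ elements, and is
covered by $L^{O(m^2)}$ translates of $T$. Hence
\begin{equation} \label{eq:weak}
q_S\le L^{O(m^2)}N\le\exp\left(O((\log\log n)^3)\right)N.
\end{equation}

It remains to remove the dependence on $m$. Identify $G_S$ with its dual group. By (ii),
for each $\xi\ne0$ the element $w\xi$ takes each value with probability at most
$X_0^{-c_0/3}$. Using (i) and Parseval's identity, we get
$$
\frac{N^3}{L}\le\E\,\mathsf E(A,wA)
=\frac1{q_S}\sum_\xi|\widehat{1_A}(\xi)|^2\,\E|\widehat{1_A}(w\xi)|^2
\le\frac{N^4}{q_S}+X_0^{-c_0/3}q_SN^2.
$$
By (\ref{eq:weak}) and the choice of $X_0$, the last term is at most $N^3/(2L)$. So
$N\ge q_S/(2L)$.
\end{proof}

\begin{lemma} \label{le:light}
There are absolute constants $c_3,C>0$ for which the following holds. Let
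$1\le|S|\le m$ and $2\le L\le(\log n)^{c_3}$. At any middle scale, each set of $S$-regular
flags of weight at least $1/L$ contains a flag with $\mu_S(x)\le L^C/q_S$.
\end{lemma}

\begin{proof}
Write $\mu=\mu_S$ and $q=q_S$. We may assume that $\mu(x)\ge1/q$ for all the flags. Take
as cells the products of two $S$-classes; there are at most $q^2$ of them. For a flag
$(g,x,x')$, let $r$ be the number of lines of its cell that are incident to $g$. After
discarding weight at most $1/(2L)$, we may assume that
$$
R\max\{\mu(x),\mu(x')\}\lessapprox r\lessapprox R\left(\mu(x)\mu(x')+e^{-\Lambda}\right)^{1/2}.
$$
The upper bound comes from Lemma~\ref{le:loc}(a), summed over the cells. The lower bound
comes from (\ref{eq:triv}), because for a fixed $g$ either class of a cell determines the
other. Since $\mu(x)\ge e^{-\Lambda/10}$, the two bounds imply that
$\mu(x)\approx\mu(x')$.

Apply Lemma~\ref{le:ent}(a), and put $N=1/\mu(x_0)$. We are left with flags of weight
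$\gtrapprox1$ that satisfy $\mu(x)\approx\mu(x')\approx1/N$ and $r\lessapprox R/N$. By
(\ref{eq:triv}), we may also assume that each remaining motion has $\gtrapprox R$ remaining
flags, which then lie in $\gtrapprox N$ cells. Let $A\subset G_S$ be the set of all labels
$\chi_S(x)$, $\chi_S(x')$ of these flags. Then $|A|\approx N$, and the affine map $h$ induced
by any remaining motion satisfies
$$
|A_h|\gtrapprox N,\qquad\text{where}\quad A_h=A\cap h^{-1}(A).
$$

For a cell with labels $(a,b)$ that contains remaining flags, let $\pi_{a,b}$ be the
distribution of the map $h$ induced by a random one of them; note that $h(a)=b$. Call the
cell \emph{spread} if, for each $v\in S$, the $v$-component of the multiplier of $h$ takes
each value with probability at most $p_v^{-c_0/2}$. Apply Lemma~\ref{le:mult} to a function
that picks, in each cell, a lift of the most popular value of this component. It shows that
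the cells that are not spread carry weight at most $mX_0^{-c_0/2}$. So the spread cells carry
weight $\gtrapprox1$. By Lemma~\ref{le:loc}(a) they contain $\gtrapprox n^2$ lines, and
therefore there are $\gtrapprox N^2$ of them. Fix $a$ such that $(a,b)$ is spread for
$\gtrapprox N$ values of $b$.

Choose $b,b'$ independently and uniformly among these values. Then choose $h$ from
$\pi_{a,b}$ and $h_1,h_2$ from $\pi_{a,b'}$, all independently. The maps $h$ and $h_1$ are
independent and identically distributed, so
$\E|A_h\cap A_{h_1}|\ge(\E|A_h|)^2/|A|\gtrapprox N$. The sets
$T_i=h_i(A_h\cap A_{h_i})\subset A$, for $i=1,2$, are independent and identically distributed
given $(b,b',h)$, so in the same way $\E|T_1\cap T_2|\gtrapprox N$.

Let $u_i$ be the multiplier of $h_i$, and put $w=u_2/u_1$. For each $z\in T_1\cap T_2$, the
points $y_i=h(h_i^{-1}(z))$ lie in $A$. As $h\circ h_i^{-1}$ maps $b'$ to $b$, they satisfy
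$y_1-b=w(y_2-b)$, that is,
$$
y_1-wy_2=(1-w)b.
$$
Since $w$ is independent of $b$, the expected number of solutions $(b,y_1,y_2)\in A^3$ of this
equation is $\gtrapprox N^2$. There are never more than $|A|^2$ solutions, and $1-w$ fails to
be a unit with probability at most $mX_0^{-c_0/2}$. So, with probability $\gtrapprox1$, there
are $\gtrapprox N^2$ solutions and $1-w$ is a unit. In that event,
$\mathsf E(A,wA)\gtrapprox N^3$, by the Cauchy--Schwarz inequality.

Condition $w$ on this event, and apply Lemma~\ref{le:sp}, with $L^{O(1)}$ in place of $L$.
Condition (ii) holds because the cells are spread and $u\bar u=1$ for every motion.
Condition (iii) holds because each label in $A$ accounts for $\gtrapprox n/N$ points of $P$,
while each child of $O_v$ contains fewer than $\eta n$ points. We get $N\gtrapprox q$, as
required.
\end{proof}

\paragraph{Pruning.}
The sieve needs a bound on the size of every class, and not only of a typical one. We obtain
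it by discarding a few points at each place.

\begin{lemma} \label{le:equi}
There are a number $W$ with $K\le W\le K^{O(1)}$, a set $P^*\subset P$ of at least $n/W$
points, and, for each place $v$, a set $V_v\subset P^*\cap O_v$ with
$|P^*\setminus V_v|\le n/(\log n)^{1/30}$, such that the following holds. For each set $S$ of
at most $m$ places, each $S$-class contains at most $Wn/q_S$ points of
$V_S=\bigcap_{v\in S}V_v$.
\end{lemma}

\begin{proof}
By (\ref{eq:few}), there are at least $n^3\log n/(2K)$ distance quadruples. So for some middle
scale $R$, which we now fix, the set of all flags has weight at least $1/L_0$, where
$L_0=16K$. This set is invariant under $(g,x,x')\mapsto(g^{-1},x',x)$. We say that the flag
$(g,x,x')$ goes \emph{from} $x$ \emph{to} $x'$.

Put $d=1/(4L_0n)$. As long as possible, delete a point for which the flags from it to
undeleted points have weight less than $d$. This destroys total weight at most
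$2dn=1/(2L_0)$. Let $P^*$ be the set that remains. By Lemma~\ref{le:loc}(a),
$|P^*|=\Omega(n/L_0)$.

For each place $v$, build a set $Z_v\subset P^*$, starting from the empty set, as follows. As
long as possible, add a point for which the flags from it that are not $v$-regular, or go to
$Z_v$, have weight at least $d/(4m)$. Put $\zeta=(\log n)^{-1/30}$. If $|Z_v|$ ever reached
$\lceil\zeta n\rceil$, then (\ref{eq:irr}) and Lemma~\ref{le:loc}(a), applied to
$Z_v\times Z_v$, would give
$$
\frac{\zeta}{16L_0m}=O\left(\eta^{1/4}+\zeta^{3/2}\right)=O\left(\zeta^{3/2}\right),
$$
which is false. So $|Z_v|\le\zeta n$. Put $V_v=P^*\setminus Z_v$. No flag from a point outside
$O_v$ is $v$-regular, so $V_v\subset O_v$.

Let $1\le|S|\le m$, and write $q=q_S$. By construction, for each $x\in V_S$ the $S$-regular
flags from $x$ to $V_S$ have weight at least $3d/4$. Put $L=C'L_0^3$, for a large absolute
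constant $C'$, and $W=L^{C+2}$. Call $x\in V_S$ \emph{heavy} if $\mu_S(x)>L^C/q$. By
Lemma~\ref{le:light}, the $S$-regular flags from heavy points have weight less than $1/L$, so
there are at most $6L_0n/L$ heavy points.

The $S$-classes partition $V_S$ into at most $q$ parts. Let $B$ be a largest part, put
$\beta=|B|/n$, and suppose that $\beta>W/q$. For each part $B'$ put
$\beta'=\max\{|B'|/n,1/q\}\le\beta$. Treating separately the parts with $\beta'>L^C/q$, which
consist of heavy points, we get
$$
\sum_{B'}(\beta')^{3/2}\le\frac{6L_0}{L}\beta^{1/2}+2\left(L^C/q\right)^{1/2}
=O\left(\beta^{1/2}L_0/L\right).
$$
The $S$-regular flags from $B$ to $V_S$ have weight at least $3\beta/(16L_0)$, and those of any
one motion lie in a single cell $B\times B'$. Let $\eps$ be a small constant multiple of
$\beta/L_0$. By (\ref{eq:triv}), weight at least $\beta/(8L_0)$ comes from motions with at
least $\eps R$ of these flags. Lemma~\ref{le:loc}(a) now gives
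$$
\frac{\beta}{8L_0}=O\Bigl(\sum_{B'}\frac{(\beta\beta')^{3/2}}{\eps}\Bigr)
=O\left(\beta L_0^2/L\right),
$$
which is false when $C'$ is large enough. Hence $\beta\le W/q$.
\end{proof}

By choosing $c$ small enough, we may assume from now on that $W\le e^{\lambda/2000}$.

\paragraph{Typical pairs.}
For $x,y\in P^*$, let $S(x,y)$ be the set of places $v$ for which $x,y\in V_v$ and
$\chi_v(x)=\chi_v(y)$. These play the role of the prime factors of $x-y$. Call an ordered pair
$(x,y)$ of distinct points of $P^*$ \emph{typical} if

\smallskip
\noindent
(T1) $\sum_{v:\,z\notin V_v}1/p_v\le1$ for both $z=x$ and $z=y$;

\noindent
(T2) $|S(x,y)|\le1.1\lambda$;

\noindent
(T3) $S(x,y)$ contains no two conjugate places.

\smallskip
At most $\lambda n/(\log n)^{1/30}$ points $z$ violate the inequality in (T1). By
Lemma~\ref{le:equi}, a given set $S$ of at most $m$ places is contained in $S(x,y)$ for at most
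$Wn^2/q_S$ pairs. So (T3) fails for $O(Wn^2/X_0)$ pairs. For $j=\lfloor\lambda/20\rfloor$ we
also get
$$
\sum_{x,y}\binom{|S(x,y)|}{j}\le Wn^2\frac{\lambda^j}{j!}.
$$
Each pair that violates (T2) contributes at least $(1.05\lambda)^j/j!$ to this sum, so there
are at most $1.05^{-j}Wn^2\le e^{-\lambda/500}Wn^2$ such pairs. All three exceptional sets of
pairs are small compared with $|P^*|^2\ge n^2/W^2$, so there are at least $n^2/(2W^2)$ typical
pairs. Let $\mathcal Q$ be the number of distance quadruples formed by two typical pairs. By
(\ref{eq:few}),
\begin{equation} \label{eq:lower}
\mathcal Q\ge\frac{n^3\log n}{4KW^4}.
\end{equation}

Each such quadruple $(x,y,x',y')$ determines two isometries $g$ with $g(x)=x'$ and $g(y)=y'$,
one of each orientation. Put $v^g=v$ if $g$ preserves orientation, and $v^g=\bar v$ otherwise.
By (T3), applied to $(x',y')$, the sets
\begin{equation} \label{eq:common}
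\{v\in S(x,y)\mid v^g\in S(x',y')\}
\end{equation}
for the two isometries are disjoint. By (T2), one of them has at most $0.55\lambda$ elements.
We \emph{charge} the quadruple to the triple $(g,x,y)$, for such an isometry $g$. Distinct
quadruples are charged to distinct triples.

Applied to $P\cup\bar P$, Theorem~\ref{th:gk}(b) shows that the bound $O(n^3/r^2)$ also holds
for orientation-reversing isometries. Let $\mathcal G$ be the set of all isometries, of either
orientation, with $|P_g|\ge e^{\Lambda}$. Then $O(\Lambda n^3)$ quadruples are charged to
isometries outside $\mathcal G$, and $\sum_{g\in\mathcal G}|P_g|=O(e^{-\Lambda}n^3)$.

\paragraph{The sieve.}
Fix $g\in\mathcal G$. For distinct $x,y\in P_g$, the integer
$$
\bigl(\ord_{v^g}(g(x)-g(y))-e_{v^g}\bigr)-\bigl(\ord_v(x-y)-e_v\bigr)
$$
does not depend on $x$ and $y$. We say that $v$ \emph{fits} $g$ if it is zero. For $x\in P_g$,
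put $\phi_v(x)=1$ if $v$ fits $g$, $x\in V_v$ and $g(x)\in V_{v^g}$, and put $\phi_v(x)=0$
otherwise. Define the following functions on $P_g\times P_g$, where $\tau_v=1/(2p_v)$:
\begin{align*}
\Phi_v(x,y)&=\phi_v(x)\phi_v(y), &
\kappa_v(x,y)&=\Phi_v(x,y)\cdot\mathbf 1[\chi_v(x)=\chi_v(y)],\\
\Delta_v&=p_v\kappa_v-\Phi_v, &
\Gamma_v&=1-\tau_v+\tau_v\Phi_v.
\end{align*}
A subscript $S$ on these symbols denotes the product over $v\in S$. The functions $\Phi_v$ and
$\Gamma_v$ are positive semidefinite kernels. So is $\Delta_v$, because
$$
\Delta_v(x,y)=\sum_{\xi\in\F_{p_v}\setminus\{0\}}\phi_v(x)\phi_v(y)
\exp\bigl(2\pi i\,\xi(\chi_v(x)-\chi_v(y))/p_v\bigr).
$$
Hence any product of these kernels has a nonnegative sum over $P_g\times P_g$. Our sieve
weight is
$$
\Psi=\prod_v\left(\Gamma_v-\tau_v\Delta_v\right).
$$
Its factor at $v$ equals $1-\tau_v$ if $\Phi_v=0$, equals $\frac12+\tau_v$ if $\kappa_v=1$, and
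equals $1+\tau_v$ otherwise. In particular, $\Psi\ge0$.

Suppose that a quadruple $(x,y,x',y')$ is charged to $(g,x,y)$. If $x,y\in V_v$,
$x',y'\in V_{v^g}$, $v\notin S(x,y)$ and $v^g\notin S(x',y')$, then $v$ fits $g$ and the factor
at $v$ is $1+\tau_v$. By (T1) and (T2), the sum of $1/p_v$ over all the other places is at
most $5$. The places with $\kappa_v(x,y)=1$ belong to the set (\ref{eq:common}), so there are
at most $0.55\lambda$ of them. Since $\frac12-0.55\log2>\frac1{10}$, we get
\begin{equation} \label{eq:big}
\Psi(x,y)\ge2^{-0.55\lambda}e^{\lambda/2-O(1)}=\Omega\left(e^{\lambda/10}\right).
\end{equation}

We now bound the total sieve weight. Write
$\langle f\rangle=\sum_{g\in\mathcal G}\sum_{x,y\in P_g}f(x,y)$, where $f$ may depend on $g$.

\begin{lemma} \label{le:sieve}
$\langle\Psi\rangle=O(W^3n^3\log n)$.
\end{lemma}

\begin{proof}
Let $|S|\le m$. If $\kappa_S(x,y)=1$, then $x,y$ lie in one $S$-class within $V_S$. As the
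places of $S$ fit $g$, the points $g(x),g(y)$ lie in one $S^g$-class within $V_{S^g}$. For
each orientation there are at most $q_S^2$ choices of these two classes. By
Lemma~\ref{le:equi} and Theorem~\ref{th:gk}(b), each choice gives $O((Wn/q_S)^3\log n)$
distance quadruples. The terms with $x=y$ contribute $O(e^{-\Lambda}n^3)=O(n^3/q_S)$. So there
is $B=O(W^3n^3\log n)$ such that, for all $|S|\le m$,
\begin{equation} \label{eq:kappa}
q_S\langle\kappa_S\rangle\le B,\qquad\text{and hence}\qquad
\langle|\Delta_S|\rangle\le\sum_{S'\subset S}q_{S'}\langle\kappa_{S'}\rangle\le2^{|S|}B.
\end{equation}

As in Brun's sieve, we truncate the expansion of $\Psi$. Apply Taylor's theorem to
$t\mapsto\prod_v(\Gamma_v-t\tau_v\Delta_v)$ on $[0,1]$, where each factor lies in
$[0,1+\tau_v]$. This gives
$$
\Psi\le\sum_{|S|<m}(-1)^{|S|}\tau_S\Delta_S\prod_{v\notin S}\Gamma_v
+e^{\lambda/2}\sum_{|S|=m}\tau_S|\Delta_S|.
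$$
By (\ref{eq:kappa}), the second term contributes at most $e^{\lambda/2}\lambda^mB/m!\le B$ to
$\langle\Psi\rangle$, because $m\ge10\lambda$.

By positive semidefiniteness, removing the signs $(-1)^{|S|}$ can only increase the
contribution of the first term. Let $J$ be a random set of places that contains each $v$
independently with probability $\tau_v$. Then
$$
\sum_{|S|<m}\tau_S\Delta_S\prod_{v\notin S}\Gamma_v
=\E\sum_{S\subset J,\ |S|<m}\Delta_S\,\Phi_{J\setminus S}.
$$
When $|J|<m$, the inner sum equals $\prod_{v\in J}(\Delta_v+\Phi_v)=q_J\kappa_J$, and
contributes at most $B$. When $|J|\ge m$, it contributes at most $3^{|J|}B$, by
(\ref{eq:kappa}), and
$$
\E\left[3^{|J|}\,\mathbf 1[|J|\ge m]\right]\le2^{-m}\,\E\,6^{|J|}\le2^{-m}e^{5\lambda/2}\le1.
$$
Altogether, $\langle\Psi\rangle\le3B$.
\end{proof}

Since $\Psi\ge0$, Lemma~\ref{le:sieve} and (\ref{eq:big}) imply that
$$
\mathcal Q=O\left(e^{-\lambda/10}W^3n^3\log n+\Lambda n^3\right)
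=O\left(e^{-\lambda/10}W^3n^3\log n\right).
$$
Comparing with (\ref{eq:lower}), we get $e^{\lambda/10}=O(KW^7)=O(e^{\lambda/250})$. This is
impossible when $\lambda$ is large. Hence (\ref{eq:few}) is false, and
Theorem~\ref{th:gen} follows. \qed

\section{Discussion}

The count of $O(n^3\log n)$ distance quadruples is tight, but our proof shows that, over a
fixed number field, it cannot be nearly tight together with the Cauchy--Schwarz step that
follows it. In the lattice, most quadruples come from the few pairs whose difference has
unusually many prime factors. We have shown that a set close to the Guth--Katz bound must
resemble the lattice enough for the same loss to occur.

The main open problem is to remove the assumption on the field. Every pattern of equal
distances that occurs in the plane also occurs with algebraic coordinates. However, the field
then depends on $P$, and we know nothing about its primes below $X_1$. Theorem~\ref{th:gen}
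reduces the general problem to finding enough such primes. It shows that if
$D(P)=O(n/\log n)$, then, for every realization of the pattern of $P$ over a field
$\mathbf k$ as in the theorem, the primes $p\in[X_0,X_1]$ for which $\mathbf k$ embeds into
$\Q_p$ have a bounded sum of reciprocals.

A second problem is to reach the exponent $1/2$, even for subsets of $\Z^2$. The constant $c$
can be computed from the proof, but it is very small, mostly because of the polynomial losses
in Lemmas~\ref{le:sp}--\ref{le:equi}. The sieve also loses something, since it examines only one
of the two isometries associated with each quadruple.

Finally, Sharir and Solomon~\cite{SS} ask whether the bound of Theorem~\ref{th:gk}(a) can be
improved when $s$ is much smaller than $N^{1/2}$. We do not answer this question. Our
Lemmas~\ref{le:mult} and~\ref{le:light} do show, for the lines that arise from distances over a
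number field, that near-equality in this bound forces arithmetic structure. It would be
interesting to prove statements of this kind for arbitrary sets of lines.

\end{document}
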